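\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fii}{\mathfrak i}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\sK}{\mathsf K}
\newcommand{\ve}{\varepsilon}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{The four coupling rates of Brownian motions\\ on connected Lie groups}
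\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the decay of the total variation distance between two sub-Riemannian Brownian motions, on every connected Lie group and for every left-invariant sub-Laplacian. Exactly four behaviours occur: exponential decay, $t^{-1/2}$, $t^{-1/2}\log t$, and no decay. An algebraic condition on the Lie algebra separates the two middle cases, and the logarithm is already present on a four-dimensional extension of the Heisenberg group. We thereby characterize the groups satisfying $\|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$. We also obtain bounded analyticity of the semigroup in the uniform norm and a quantitative Liouville theorem on all amenable connected Lie groups.
\end{abstract}

\section{Introduction}

Successful couplings of sub-Riemannian Brownian motions have mostly been studied one group at a time. Co-adapted couplings on the Heisenberg group and on the free step 2 Carnot groups go back to Ben Arous, Cranston and Kendall \cite{BCK} and to Kendall \cite{Ken}. Banerjee, Gordina and Mariano \cite{BGM} reached the optimal rate on the Heisenberg group by giving up co-adaptedness, and further groups were treated by B\'en\'efice \cite{Ben} and by Luo and Neel \cite{LN}. Our starting point is the work of Arnaudon, B\'en\'efice, Bonnefont and F\'eral \cite{ABBF} on free step 2 Carnot groups. They write the position at a fixed time as a polynomial in Gaussian vectors, couple by shifting these vectors, and deduce total variation and gradient estimates of Euclidean order. We ask on which Lie groups such estimates hold, and what replaces them on the others.

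Let $G$ be a connected Lie group with Lie algebra $\fg\neq0$, and let $X_1,\dots,X_q$ be left-invariant vector fields generating $\fg$. Write $L=\frac12\sum X_i^2$, $P_t=e^{tL}$, $\nabla f=(X_1f,\dots,X_qf)$, and let $d$ be the Carnot--Carath\'eodory distance. If $\mu_t^x$ is the law at time $t$ of the $L$-diffusion started at $x$, the meeting time $\tau$ of any coupling satisfies $\P(\tau>t)\ge\dTV(\mu_t^x,\mu_t^y)$, and some coupling gives equality for all $t$ \cite{SS}. The best coupling rate is therefore
\[
\Lambda(t)=\sup_{x\ne y}\frac{\dTV(\mu_t^x,\mu_t^y)}{d(x,y)} .
\]

On groups of polynomial growth, $\Lambda(t)\le Ct^{-1/2}$ by a theorem of Saloff-Coste \cite{SC}. Baudoin and Yang \cite{BY} have recently proved much stronger gradient inequalities on all connected Lie groups, but these are uniform in time only under polynomial growth. In exponential growth, $\Lambda(t)\to0$ when $G$ is amenable, by the classical Liouville theorem (see \cite{Rau}), and the entropy method of \cite{EK,BDKY} leads to the order $t^{-1/4}$. The order $t^{-1/2}$, which is an $L^1$ bound on the gradient of the heat kernel, is known for distinguished Laplacians on particular solvable groups \cite{HS,MOV}. There it is the main input of a Calder\'on--Zygmund theory, whose geometric part was extended to all amenable groups by Hebisch \cite{Heb}. To our knowledge, the order of $\Lambda$ on a general amenable group was not known.

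Recall that $G$ is amenable if and only if the Levi factor of $\fg$ is compact. A Lie algebra has \emph{type R} if every $\ad Y$ has purely imaginary spectrum.

\begin{defi}\label{D}
An amenable Lie algebra $\fe\rtimes\fq$ with $\fe\ne0$ is \emph{one-sided} if $\fq$ has type R and there is a nonzero character $\chi:\fq\to\R$ such that, for each $Y\in\fq$, the real parts of the eigenvalues of $\ad Y$ on $\fe$ all have the sign ($+$, $-$ or $0$) of $\chi(Y)$. It is \emph{sheared} if, in addition, some $Y\in\ker\chi$ acts on $\fe$ by a map which is not semisimple.
\end{defi}

\begin{thm}\label{T}
For every connected Lie group $G$, every $L$ as above and all $t\ge2$:
\begin{enumerate}
\item[(i)] if $G$ is compact, $\Lambda(t)\le Ce^{-ct}$;
\item[(ii)] if $G$ is amenable and noncompact, and $\fg$ has no sheared quotient, $\Lambda(t)\asymp t^{-1/2}$;
\item[(iii)] if $G$ is amenable and $\fg$ has a sheared quotient, $\Lambda(t)\asymp t^{-1/2}\log t$;
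\item[(iv)] if $G$ is not amenable, $\Lambda(t)\asymp1$.
\end{enumerate}
\end{thm}

The constants depend on $L$, but the order does not. Case (ii) contains the groups $N\rtimes\R^k$ with $N$ nilpotent and $\R^k$ acting diagonally with no zero weight, since Cartan subalgebras then act semisimply in every quotient. It thus covers every sub-Laplacian on the Iwasawa groups of any rank, on Damek--Ricci groups and on Sol. The basic example of case (iii) is the following extension of the Heisenberg group:
\[
\left\{\begin{pmatrix}e^x&ye^x&u\\0&e^x&v\\0&0&1\end{pmatrix}:\ x,y,u,v\in\R\right\}.
\]
Informally, $\log|v_t|$ records the maximum $m$ of $x_s$ on $[0,t]$, and $u_t/v_t$ records the value of $y_s$ at the time of this maximum. That value has spread $m$, so a unit shift of $y_0$ is detected with probability about $1/m$. Averaging over $m\le\sqrt t$ produces the logarithm.

\begin{cor}\label{C}
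The inequality $\|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$ holds for all $t>0$ if and only if $G$ is amenable and $\fg$ has no sheared quotient. On every amenable $G$,
\[
\|\nabla P_tf\|_\infty\le \frac{C\log(2+t)}{\sqrt t}\|f\|_\infty,\qquad
\|LP_tf\|_\infty\le\frac Ct\|f\|_\infty\qquad(t>0),
\]
and harmonic functions of growth $o(r/\log r)$ are constant. If there is no sheared quotient, the same holds for growth $o(r)$.
\end{cor}

As in \cite{ABBF}, the proof shifts Gaussian vectors by the least-squares solution of a linear equation. The Wishart matrix of \cite{ABBF} is replaced by a sum of random matrix products, whose smallest eigenvalue we control through the increments of its log-determinant. This is a matrix analogue of the entropy method. It gives the order $t^{-1/2}\log t$ on all amenable groups. To decide whether the logarithm is needed, we show that, to first order, the coupling can only be obstructed by one one-sided quotient at a time.

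Section~\ref{S2} describes the Brownian motion on an amenable group, and Section~\ref{S3} proves the logarithmic upper bound. One-sided groups are studied in Section~\ref{S4}. The general case is reduced to them in Section~\ref{S5}, and Corollary~\ref{C} is proved in Section~\ref{S6}.

\section{Description of the Brownian motion on an amenable group}\label{S2}

\subsection{Notation and known estimates}

Let $(g_t)$ be the diffusion started at $e$ and $\mu_t$ the law of $g_t$, which is also that of $g_t^{-1}$. Put $|g|=d(e,g)$, $\gamma_j=g_{j-1}^{-1}g_j$ and $Z_j=\sup_{0\le s\le1}|g_j^{-1}g_{j+s}|$. For a signed measure $\sigma$, let $\|\sigma\|$ be the mass of $|\sigma|$. We set
\[
D_t(h)=\|\delta_h*\mu_t-\mu_t\|=2\dTV(\mu_t^x,\mu_t^{xh}),\qquad \Phi(t)=\sup_{|h|\le1}D_t(h).
\]
The function $D_t(h)$ is subadditive in $h$ and nonincreasing in $t$. Quotients and covers of $G$ carry the images of the $X_i$, and passing to a quotient decreases $D_t$. We say that $G$ has \emph{Euclidean rate} if $\Phi(t)\le Ct^{-1/2}$. Positive constants $c,C$ may change from line to line. We use three sets of known facts.

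\smallskip\noindent
\textbf{(A) Local theory} \cite{VSC,Rob}. Nonnegative solutions of $Lu=\lambda u$, $0\le\lambda\le1$, on a connected open set are bounded on compact subsets, together with each of their derivatives, by a constant times their value at a fixed point. The density of $\mu_1$ is at least $ce^{-C|g|^2}$, and $Z_0$ has Gaussian tails. For $t\le1$, $\Lambda(t)\le Ct^{-1/2}$ and $\E|g_t|\le C\sqrt t$. For $|h|\le1$, $\int(1+|g|)\,|\delta_h*\mu_1-\mu_1|(dg)\le C|h|$. Since $D_t(g)\le(1+|g|)\Phi(t)$, the last bound gives
\begin{equation}\label{LP}
\tfrac12\Phi(t)\le\Lambda(t)\le C\Phi(t-1),\qquad t\ge2 .
\end{equation}

\smallskip\noindent
\textbf{(B) Type R.} If $\fg$ has type R, then $G$ has polynomial growth \cite{Gui}. For all $t>0$, $\Lambda(t)\le Ct^{-1/2}$ and $\E|g_t|^p\le C_pt^{p/2}$ \cite{SC}. Positive solutions of $Lu=\lambda u$, $\lambda\geq0$, on a ball of radius $R$ satisfy $|\nabla\log u|\le C(R^{-1}+\sqrt\lambda)$ on the concentric ball of radius $R/4$ \cite[Theorems D and 8.10]{BY}. If $G$ is simply connected, it is a closed cocompact subgroup of a group $\hat N\rtimes\sK$, with $\hat N$ simply connected nilpotent (the nilshadow) and $\sK$ compact \cite[Chapter III]{DER}.

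\smallskip\noindent
\textbf{(C) Gaussian polynomials.} Let $\eta$ be a standard Gaussian vector of any dimension. Let $F\ne0$ be a polynomial and $U$ a polynomial vector field, both of degree at most $k$. Expansion in Hermite polynomials gives $\|\nabla F\|_2\le\sqrt k\|F\|_2$ and $\|\eta\cdot U-\operatorname{div}U\|_2\le\sqrt{k+1}\|U\|_2$. Moreover $\P(|F|\le\delta\|F\|_2)\le C_k\delta^{1/k}$ \cite{CW}.

\subsection{Weights and the exponential radical}

Until Section~\ref{Send}, $G$ is amenable and simply connected. Let $\fr$ be the radical of $\fg$. A \emph{module} is a finite-dimensional real representation $(\rho,V)$ of $G$. The ideal $[\fg,\fr]$ acts nilpotently on every module and trivially on irreducible ones \cite[Ch.~I, \S5.3]{Bou}, and $\fg/[\fg,\fr]$ is the sum of a compact semisimple algebra and an abelian one. This has two consequences.

First, if every one-parameter subgroup of $\rho(G)$ is bounded, then $[\fg,\fr]$ acts trivially and $\rho(G)$ is bounded. We call this the \emph{boundedness criterion}.

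Second, by Schur's lemma, an irreducible module has a Euclidean norm with $|\rho(g)v|=e^{\chi(g)}|v|$, for a homomorphism $\chi:G\to\R$ called its \emph{weight}. The weights of a module are those of its composition factors, and its \emph{top weights} are those of its irreducible quotients. Weights are linear forms in the abelianization $a(g)\in\fg/[\fg,\fg]$, and $a(g_t)$ is a nondegenerate Euclidean Brownian motion. Put
\[
\ell_t=\log(2+t)+\sup_{s\le t}|a(g_s)|+\sup\{|g_s^{-1}g_{s'}|:\ s,s'\le t,\ |s-s'|\le1\}.
\]
Then $\E\ell_t^p\le C_pt^{p/2}$ for $t\ge1$, and for every module
\begin{equation}\label{growth}
\|\rho(g_s^{-1}g_{s'})\|\le e^{C\ell_t},\qquad s,s'\le t .
\end{equation}
Indeed, cut the interval into steps of length at most $1$. Write the matrix of each step as its block diagonal part plus a strictly upper triangular part, relative to a composition series, and expand the product. There are at most $(2+t)^{\dim V}$ nonzero terms, each with fewer than $\dim V$ strictly triangular factors. These factors, and the products of consecutive diagonal factors, have norm at most $e^{C\ell_t}$.

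Let $\fe$ be the span of the $v\in\fg$ such that $\Ad(g)^kv\to0$ as $k\to\infty$ for some $g\in G$. It is an ideal contained in $[\fg,\fr]$, and $\fg/\fe$ has type R. As a module, \emph{$\fe$ has no zero top weight}, because contracted vectors vanish in a quotient on which $G$ acts isometrically. The closed normal subgroup $E=\exp\fe$ is nilpotent and simply connected. It is the exponential radical of Guivarc'h and Osin \cite{Osi}, and
\begin{equation}\label{dist}
1+|e^v|\asymp\log(2+|v|),\qquad v\in\fe .
\end{equation}
For the upper bound, conjugation gives $|e^{sv}|\le C\log(2+|s|)$ for each contracted $v$. Taking commutators down the lower central series, any $e^v$ is a product of boundedly many such elements, with $s$ polynomially bounded in $|v|$. For the lower bound, take a module $\pi$ faithful on $\fg$. Then $\pi(e^v)$ is unipotent, so $|v|\le C\|\pi(e^v)\|^C$.

Write $g_t=g'e^v$, where $|g'|$ is the length of the image of $g_t$ in $G/E$. The last inequality, together with (B), \eqref{growth} and \eqref{dist}, gives
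\begin{equation}\label{diff}
\E|g_t|^p\le C_pt^{p/2},\qquad t\ge1 .
\end{equation}

\subsection{Growth of covectors}

Elements $\xi$ of $V^*$ are written as row vectors. The next lemma says that a given covector grows with positive probability, even if the path has to avoid a half-space.

\begin{lem}\label{escape}
Let $\chi:G\to\R$ be a continuous homomorphism, possibly zero, and let $V$ have no top weight in $\R_{\ge0}\chi$. There is $K$ such that, for each $\theta\in(0,1)$, there are $c,r_0>0$ with the following property. For $r\ge r_0$, $n=\lceil r^2\rceil$ and every unit $\xi\in V^*$, with probability at least $c$,
\[
\max_{j<n}|\xi\rho(g_j)|\ge e^r,\qquad \ell_n\le Kr,\qquad |a(g_n)|\le\theta r,\qquad\sup_{s\le n}\chi(g_s)\le\theta r .
\]
\end{lem}

\begin{proof}
Let $\mathcal A$ be the algebra spanned by $\rho(G)$, $\mathcal J$ its radical, and $\mathcal J^0=\mathcal A$. The space $W=\{\zeta\in V^*:\zeta\mathcal J=0\}$ is a direct sum of duals of irreducible quotients of $V$. So for each $\zeta\in W$ there is a top weight $\beta$ with $|\zeta\rho(g)|\ge c|\zeta|e^{\beta(g)}$ for all $g$.

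Fix $K_1\ge2$, to be chosen, and put $b_k=\max\{|\xi A|:A\in\mathcal J^k,\|A\|\le1\}$. Let $k<\dim V$ be the largest index with $b_k\ge e^{-K_1^kr}$. Put $R=K_1^kr$ and let $A$ achieve $b_k$. Then $\xi A$ is within $Cb_{k+1}\le Ce^{-K_1R}$ of $W$. For large $r$ there is thus a top weight $\beta$ such that
\begin{equation}\label{xiA}
|\xi A\rho(g)|\ge ce^{\beta(g)-R}-Ce^{-K_1R}\|\rho(g)\|\qquad\text{for all }g .
\end{equation}

Since $\beta\notin\R_{\ge0}\chi$, we can fix $a_\beta$ with $\beta(a_\beta)=4$ and $\chi(a_\beta)\le0$. Let $g'_s=g_1^{-1}g_{1+s}$ and $j=\lfloor n/2\rfloor$, and take $\theta'$ small in terms of $\theta$. Require that $a(g'_s)$ stay within $\theta'r$ of the piecewise linear path through $0,Ra_\beta,0$ at times $0,j,n-1$, and that $Z_1,\dots,Z_{n-1}\le r$. As $R/r$ is bounded, scaling and the Cameron--Martin formula show that this event has probability at least $c$ for large $r$. On it, $\beta(g'_j)\ge3R$, and $\|\rho(g'_j)\|\le e^{C_1R}$ by \eqref{growth}, with $C_1$ independent of $K_1$ and $\theta$. Choose $K_1\ge C_1$. Then \eqref{xiA} gives $|\xi A\rho(g'_j)|\ge ce^{2R}$.

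Finally, $g_1$ has full support. By compactness of the unit sphere of $\mathcal A^*$, we have $\P(|\lambda(\rho(g_1))|\ge c\|\lambda\|)\ge c$ for all $\lambda\in\mathcal A^*$. Hence, given $g'$, with probability at least $c$ we have $|\xi\rho(g_1g'_j)|\ge ce^{2R}\ge e^r$ and $Z_0\le\theta'r$. All four conditions then hold, with $K=CK_1^{\dim V}$.
\end{proof}

\subsection{The description with Gaussian vectors}\label{SG}

Suppose $\fe\ne0$ and let $\rho=\Ad|_\fe$. Take a standard Gaussian vector $\eta$ in $\fe$ and an independent point $k$, uniform on a small piece of a smooth section of $G\to G/E$. By (A) and \eqref{dist}, $\mu_1$ dominates a positive multiple of the law of $e^\eta k$. We may therefore assume that
\[
\gamma_j=e^{\ve_j\eta_j}k_j ,
\]
where the pairs $(\ve_j,k_j)\in\{0,1\}\times G$ are i.i.d., $\P(\ve_j=1)>0$, and the $\eta_j$ are independent standard Gaussian vectors, independent of $\mathcal F=\sigma(\ve_j,k_j:j\ge1)$.

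Given $\mathcal F$, the point $g_n$ is a function of $\eta=(\eta_1,\dots,\eta_n)$. Its differential, translated on the right to the identity, is the map $A:\fe^n\to\fe$ with blocks
\[
\ve_j\,\rho(g_{j-1})\,\frac{e^{\ad\eta_j}-1}{\ad\eta_j}.
\]
Since $\fe$ is a nilpotent ideal, the entries of $A$ are polynomials in $\eta$ of degree at most $\dim\fe$, whatever $n$ is. If some $\ve_j$, $j\le n$, equals $1$, the matrix $M_n=AA^T$ is invertible. We then put
\[
\Delta=\det M_n,\qquad U_v=\Delta A^TM_n^{-1}v,\qquad \cN_n(v)=\|U_v\|_2/\|\Delta\|_2\qquad(v\in\fe),
\]
the $L^2$ norms being conditional on $\mathcal F$. Otherwise we put $\cN_n(v)=\infty$ for $v\neq0$. For an ideal $\fii\subset\fe$, let $\cN_n(\fii)$ be the supremum of $\cN_n$ on the unit ball of $\fii$.

\begin{lem}\label{gauss}
Let $\mu_n^{\mathcal F}$ be the law of $g_n$ given $\mathcal F$. With constants independent of $n$ and $v$,
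\begin{equation}\label{shift}
\|\delta_{e^v}*\mu_n^{\mathcal F}-\mu_n^{\mathcal F}\|\le C\cN_n(v)^c .
\end{equation}
For each $p<1$ there is $c_p>0$ such that, with conditional probability at least $p$, some $\xi\in\fe^*$ satisfies $\xi M_n\xi^T\le1$ and $\xi v\ge c_p\min(\cN_n(v),1)$.
\end{lem}

\begin{proof}
We may assume $0<\cN_n(v)<\infty$, and divide $\Delta$ and $U_v$ by $\|\Delta\|_2$. Both are polynomials of bounded degree, and $AU_v=\Delta v$. We use the regularized integration by parts of \cite{NP}. For $f\in C_c^\infty(G)$ with $|f|\le1$, the function $F_s=f(e^{sv}g_n)$ satisfies $\Delta\,\partial_sF_s=U_v\cdot\nabla_\eta F_s$. So, conditionally on $\mathcal F$ and for $\delta\in(0,1]$,
\[
\frac d{ds}\E\Big[\frac{\Delta F_s}{\Delta+\delta}\Big]
=\E\Big[F_s\Big(\frac{\eta\cdot U_v-\operatorname{div}U_v}{\Delta+\delta}+\frac{U_v\cdot\nabla_\eta\Delta}{(\Delta+\delta)^2}\Big)\Big].
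\]
By (C), the right side is at most $C\cN_n(v)\delta^{-2}$ in absolute value, and $\E[\delta/(\Delta+\delta)]\le C\delta^c$. The choice $\delta=\min(1,\cN_n(v)^{1/3})$ proves \eqref{shift}.

Next, $\max\{\xi v:\xi M_n\xi^T\le1\}=|U_v|/\Delta$. The second assertion follows from (C) applied to $|U_v|^2$ and Markov's inequality applied to $\Delta$.
\end{proof}

\section{Distance in total variation on amenable groups}\label{S3}

\subsection{The smallest eigenvalue}

\begin{prop}\label{logdet}
Let $V$ have no zero top weight. Let $B_j$ be nonnegative symmetric matrices such that the pairs $(\gamma_j,B_j)$ are i.i.d., $\P(\det B_1>0)>0$ and $\E\log^2(2+\|B_1\|)<\infty$. Then $M_n=\sum_{j=1}^n\rho(g_{j-1})B_j\rho(g_{j-1})^T$ satisfies
\[
\P\big(\lambda_{\min}(M_n)\le e^r\big)\le Cr/\sqrt n,\qquad r,n\ge1 .
\]
\end{prop}

\begin{proof}
We use the following elementary inequality: if $M'\ge M>0$ and $\xi\neq0$, then
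\begin{equation}\label{det}
\det M'/\det M\ge\xi M'\xi^T/\xi M\xi^T .
\end{equation}
Let $p$ be the probability in question and $s=\lceil4r^2\rceil$. We may assume that $r$ is large and $s\le n/2$. Let $M^{(k)}$ be the part of the sum with $k<j\le n$. For small $c_0$, the event $\Omega$ that $B_j\ge c_0I$ for some $j\in(n/2,n]$ has probability at least $1-e^{-cn}$. By \eqref{growth},
\begin{equation}\label{total}
\E\big[\log\det M^{(0)}-\log\det M^{(\lfloor n/2\rfloor)};\,\Omega\big]\le C\sqrt n .
\end{equation}

Let $k\le n/2$ be a positive multiple of $s$. The matrix $\rho(g_k)^{-1}M^{(k)}\rho(g_k)^{-T}$ depends only on the pairs of index larger than $k$, and has the law of $M_{n-k}\le M_n$. So with probability at least $p-e^{-cn}$, $\Omega$ occurs and this matrix has a unit eigenvector $\xi$ with eigenvalue at most $e^r$.

Condition on these pairs. The backward walk $j\mapsto g_k^{-1}g_{k-j}$ has independent steps of law $\mu_1$. By Lemma~\ref{escape} with $\chi=0$, with probability at least $c$ there is a first $j<s$ such that $|\xi\rho(g_k^{-1}g_{k-j})|\ge e^{2r}$. With probability at least $c$ again, the pair of index $k-j$ satisfies $\rho(\gamma)^{-1}B\rho(\gamma)^{-T}\ge c_0I$. Then \eqref{det}, applied to $\xi\rho(g_k)^{-1}$, gives $\log\det M^{(k-s)}-\log\det M^{(k)}\ge r$.

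These increments are always nonnegative on $\Omega$. Summing over $k$ and using \eqref{total}, we obtain $c\,(n/s)\,r\,(p-e^{-cn})\le C\sqrt n$, which is the claim.
\end{proof}

Apply this to the matrix of Section~\ref{SG}. The second part of Lemma~\ref{gauss}, used for a unit vector maximizing $\cN_n$, gives
\begin{equation}\label{tail}
\P\big(\cN_n(\fe)\ge e^{-r}\big)\le Cr/\sqrt n,\qquad r\ge1 .
\end{equation}
By \eqref{shift} and \eqref{tail}, $D_n(e^v)\le C\,\E\min(1,|v|\cN_n(\fe))^c\le C\log(2+|v|)/\sqrt n$. With \eqref{dist}, this is the Euclidean rate along $E$:
\begin{equation}\label{vertical}
D_t(h)\le C(1+|h|)/\sqrt t,\qquad h\in E,\ t>0 .
\end{equation}

\subsection{The logarithmic upper bound}

We first describe how a maximal coupling is lifted from a quotient. Let $I$ be a closed normal subgroup, $\pi:G\to G/I$ the projection, and $\sigma$ a finite signed measure. Weighting $\sigma^\pm$ by the densities of $\pi\sigma^+\wedge\pi\sigma^-$ with respect to $\pi\sigma^\pm$, we obtain
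\begin{equation}\label{split}
\sigma=\sigma'+\sigma'',\qquad|\sigma|=|\sigma'|+|\sigma''|,\qquad\pi\sigma'=0,\qquad\|\sigma''\|=\|\pi\sigma\| .
\end{equation}
By disintegration, $\sigma'=\int(\delta_x-\delta_y)\,m(dx,dy)$, where $m$ is carried by $\{x^{-1}y\in I\}$ and has marginals $\sigma'^\pm$. In particular, if $\sigma$ is carried by $\{|x|\le r\}$ and $\|\nu\|\le1$, then
\begin{equation}\label{lift}
\|\sigma*\nu\|\le\|\pi\sigma\|+\|\sigma\|\sup\{\|\delta_h*\nu-\nu\|:\ h\in I,\ |h|\le2r\}.
\end{equation}

\begin{prop}\label{upper}
If $1\le r\le\sqrt t$ and $|h|\le r$, then $\displaystyle D_t(h)\le C\frac r{\sqrt t}\log\frac{2\sqrt t}r$.
\end{prop}

\begin{proof}
We try to couple the projections on $G/E$ at the times $t_k=(2^k-1)r^2$. Put $\sigma_0=\delta_h-\delta_e$ and split $\sigma_k*\mu_{2^kr^2}=\tau_{k+1}+\sigma_{k+1}$ as in \eqref{split}, with $I=E$ and $\pi\tau_{k+1}=0$. Then $\|\sigma_k\|=\|\pi(\sigma_0*\mu_{t_k})\|\le C2^{-k/2}$ by (B). With $w(\sigma)=\int(1+|x|)\,d|\sigma|$, \eqref{diff} gives
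\[
w(\tau_{k+1})+w(\sigma_{k+1})\le w(\sigma_k)+C2^{k/2}r\|\sigma_k\|\le w(\sigma_k)+Cr .
\]
Let $J$ be the largest index with $t_J\le t/2$. Then $\sum_{k=1}^Jw(\tau_k)\le Cr(J+1)$ and
\[
\sigma_0*\mu_t=\sigma_J*\mu_{t-t_J}+\sum_{k=1}^J\tau_k*\mu_{t-t_k}.
\]
The first term has norm at most $Cr/\sqrt t$, and $\|\tau_k*\mu_{t-t_k}\|\le Cw(\tau_k)/\sqrt t$ by \eqref{vertical}.
\end{proof}

Together with (A) and \eqref{LP}, this shows that for all $t>0$ and $h\in G$,
\begin{equation}\label{holder}
\Lambda(t)\le\frac{C\log(2+t)}{\sqrt t},\qquad D_t(h)\le C\Big(\frac{1+|h|}{\sqrt t}\Big)^{2/3}.
\end{equation}

\subsection{Regularity in time}

\begin{prop}\label{time}
For all $t>0$, $\|\partial_t\mu_t\|\le C/t$.
\end{prop}

\begin{proof}
We follow the argument of Kato \cite{Kat}, on the space $C_0(G)$. We have $\|P_{(n+1)t}-P_{nt}\|\le\E D_{nt}(g_t)$. Use the first bound in \eqref{holder} and (A) for $t\le1$, and the second bound and \eqref{diff} for $t\ge1$. They give an $n$ for which this norm is at most $1$ for all $t>0$.

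The polynomial $q(z)=1-\frac12(-z)^n(1-z)$ is divisible by $1+z$, and $\|q(P_t)^{-1}\|\le2$. Hence $\|(I+P_t)^{-1}\|\le C$. For real $\tau\ne0$ and $t=\pi/|\tau|$,
\[
I+P_t=(i\tau-L)\int_0^te^{-i\tau s}P_s\,ds ,
\]
so $\|(i\tau-L)^{-1}\|\le C/|\tau|$. For a bounded semigroup this resolvent estimate implies $\|LP_t\|\le C/t$ \cite[\S3.7]{ABHN}.
\end{proof}

\section{Distance in total variation on one-sided groups}\label{S4}

\subsection{Some preliminaries}

In this section $G=E\rtimes Q$ has a one-sided Lie algebra, so that $E$ is its exponential radical. Normalize $\chi$ so that $\chi(g_t)$ is a standard Brownian motion, and let $T_m$ be its hitting time of $m$. Put $H=Q\cap\ker\chi$, which is connected, and $\rho=\Ad|_\fe$. By the boundedness criterion, $\fg$ is sheared exactly when $\rho(H)$ is unbounded.

Fix $X\in\fq$ with $\chi(X)=1$ and decompose $\fe$ according to the real parts of the eigenvalues of $\ad X$. Since $\fq$ has type R, the summands are $Q$-modules, and each has a single weight. The expansion used for \eqref{growth} then gives
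\begin{equation}\label{contract}
\|\rho(w)\|\le C(1+|w|)^Ce^{c\chi(w)}\qquad\text{for }w\in Q,\ \chi(w)\le2 .
\end{equation}
The polynomial factor can be dropped if $\rho(H)$ is bounded.

Let $[n]$ be the distance from $e$ to $n$ for a left-invariant Riemannian metric on $E$. Each of $[n]$ and $|\log n|$ is polynomially bounded in the other. Write $g_s=n_sw_s$ and $g_{T_m}=w_{T_m}n'_m$, with $n_s,n'_m\in E$ and $w_s\in Q$.

\begin{lem}\label{ladder}
(a) The variables $n'_m$, $T_m/m^2$ and $|w_{T_m}|/m$, for $m=1,2,\dots$, are tight.

(b) For $t\ge1$, $\P(\sup_{s\le t}[n_s]\le C)\ge c/\sqrt t$.

(c) Suppose $\rho(H)$ is bounded. Then $\sup_m\E[n'_m]^p<\infty$ for each integer $p\ge1$. If $\zeta$ is an independent exponential time of rate $\ve^2/2$, with $\ve\le1$, then $\E([n_\zeta]^p;\zeta<T_1)\le C_p\ve$.
\end{lem}

\begin{proof}
Cutting the path at integer times gives
\begin{equation}\label{sum1}
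[n_s]\le C\sum_{0\le j\le s}\|\rho(w_j)\|e^{CZ_j}.
\end{equation}
Put $W_j=\sum_{i\le j}e^{Z_i}$. For $s\le T_1$, the $j$th term is at most $Ce^{c\chi(g_j)}W_j^C$. Also $g_{T_m}=u_m\nu_m\cdots u_1\nu_1$, where the $(u_i,\nu_i)$ are independent copies of $(w_{T_1},n'_1)$. Thus
\begin{equation}\label{sum2}
[n'_m]\le\sum_{i\le m}\|\rho(u_{i-1}\cdots u_1)^{-1}\|\,[\nu_i].
\end{equation}

(a) Since $T_1$ has a polynomial tail, so have $|u_1|$ and, by \eqref{sum1}, $[\nu_1]$. As $\chi(u_i)=1$, \eqref{contract} shows that the infinite series in \eqref{sum2} converges almost surely. The other two claims follow from scaling, \eqref{diff} and Ottaviani's maximal inequality.

(b) Let $F$ be the event that $\chi(g_s)\le2-(1+s)^{1/4}$ for all $s\le t$. This boundary is convex and integrable against $s^{-3/2}ds$ at infinity, so $\P(F)\ge c/\sqrt t$ by \cite{Uch}. If $j+1\le t/2$, the probability of $T_1\ge t$ given the path up to time $j+1$ is at most $CW_j/\sqrt t$. Therefore
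\[
\P\big(F,\ W_j>A(j+1)^4\big)\le\frac{C}{A(j+1)^2\sqrt t}.
\]
For $j+1>t/2$ the same bound follows from Markov's inequality. For large $A$, with probability at least $c/\sqrt t$, $F$ occurs and $W_j\le A(j+1)^4$ for all $j$. The sum \eqref{sum1} is then bounded.

(c) Put $Y_j=1_{\{j<T_1\}}e^{c\chi(g_j)+CZ_j}$. The transition densities of Brownian motion killed at $1$ satisfy $\sum_{j\ge1}q_j(x,y)\le C(1+|y|)$. Hence $\E\sum_jY_j^q$ is bounded uniformly in the starting point, for each $q\geq1$. Expanding $(\sum Y_j)^p$ and using the Markov property, we see that $\sum Y_j$ has all moments, whatever $c$ and $C$ are. The first claim now follows from \eqref{sum1} and \eqref{sum2}.

For the second, expand $(\sum_{j\le\zeta}Y_j)^p$ and let $j$ be the largest index in a term. Given the path up to time $j+1$, the probability of $j\le\zeta<T_1$ is at most $C\ve(1+|\chi(g_j)|+Z_j)$. The last factor is absorbed by changing $c$ and $C$ in $Y_j$.
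\end{proof}

\subsection{The lower bound in the sheared case}

\begin{prop}\label{lower}
If $\rho(H)$ is unbounded, there is $y\in H$ such that, for large $t$, the total variation distance between the laws of $n_t$ and $yn_ty^{-1}$ is at least $ct^{-1/2}\log t$.
\end{prop}

\begin{proof}
\emph{Step 1: algebraic reduction.} Let $V$ be a quotient of the $Q$-module $\fe$, of minimal dimension among those on which $H$ is unbounded. It has a single weight $\lambda\chi$, with $\lambda>0$. In this proof $\rho$ denotes the action on $V$. The real Zariski closure $\mathbf H$ of $\rho(H)$ acts isometrically on the composition factors. Hence $\mathbf H=U\rtimes\sK$ with $U$ unipotent and $\sK$ compact, and the Lie algebra $\fu$ of $U$ is nonzero. We give $V$ a $\sK$-invariant norm.

The group $\rho(Q)$ normalizes $\mathbf H$ and $U$. By minimality the submodule $V'=\fu V$ is irreducible, so $\fu V'=0$ and $U=1+\fu$. Maximal compact subgroups of $\mathbf H$ are conjugate under $U$, so some $A\in\rho(e^X)U$ normalizes $\sK$. Conjugation by $A$ on $\fu$ has eigenvalues of modulus one. Its $m$th power thus has norm of order $(1+|m|)^p$ for some integer $p\ge0$.

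If $w\in Q$ satisfies $\chi(w)=m\in\{1,2,\dots\}$ and $|w|\le C_1m$, then $w$ is a product of $O(m)$ elements of a fixed compact subset of $\chi^{-1}(\mathbb Z)$. Multiplying out in $U\langle A\rangle\sK$, we find
\begin{equation}\label{form}
\rho(w)=A^m(1+b)k,\qquad k\in\sK,\quad b\in\fu,\quad\|b\|\le Cm^{p+1}.
\end{equation}

For $Y\in\fu$ put $Y_m=A^{-m}YA^m$. The space $\fu_0=\{Y:\|Y_m\|=o(m^p)\}$ is proper and $\sK$-invariant. We claim that for some $y\in H$ the Jordan decomposition $\rho(y)=y_e(1+Y)$ has $Y\notin\fu_0$. Otherwise, every element of $H$ has bounded powers in the affine action of $\mathbf H$ on $\fu/\fu_0$. By the boundedness criterion $H$ then fixes a point. So does $\mathbf H$, which is absurd since $U$ acts transitively. Fix such a $y$. Then $\|Y_m\|\ge cm^p$ for $m\geq1$, and $y_e\in\mathbf H$ has bounded powers.

\emph{Step 2: a test function.} Let $\beta$ be the projection of $V$ on an irreducible quotient. Then $\mathbf H$ preserves $|\beta(v)|$, and $A$ multiplies it by $e^\lambda$. For a large constant $C_0$, let $\Omega_m$ be the set of the $A^mv$ such that
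\[
|v|\le C_0m^{p+1},\quad\operatorname{dist}(v,V')\le C_0,\quad C_0^{-1}\le|\beta(v)|\le C_0,\quad|Y_mv|\ge m^p/C_0 .
\]
We have $A^{-m}\rho(y)^jA^mv=Rv+jRY_mv$, where $R=A^{-m}y_e^jA^m=(1+b)k$ with $\|b\|\le Cm^p$. For $v$ as above, $|Rv|\le Cm^{p+1}$ and $|RY_mv|=|Y_mv|$. So an orbit of $\rho(y)$ visits $\Omega_m$ at most $Cm$ times. Since $|\beta|$ is constant on the orbit, it meets only boundedly many of the $\Omega_m$.

Consequently, if $\psi=c\sum_mm^{-1}1_{\Omega_m}$ with $c$ small, the function $f=\sum_{j\ge0}\psi\circ\rho(y)^j$ takes values in $[0,1]$, and $f-f\circ\rho(y)=\psi$. Let $v_t$ be the image of $\log n_t$ in $V$. The distance to be estimated is at least $\E\psi(v_t)$, so it suffices to prove
\begin{equation}\label{shell}
\P(v_t\in\Omega_m)\ge c/\sqrt t,\qquad1\le m\le t^{1/4}.
\end{equation}

\emph{Step 3: proof of \eqref{shell}.} Cut the path at $T_m$ and $T_m+1$, and write
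\[
g_t=(w_{T_m}n'_m)(\nu u)(n''w''),\qquad \nu,n''\in E,\quad u,w''\in Q .
\]
By Lemma~\ref{ladder}(a),(b), with probability at least $c/\sqrt t$ we have $T_m+1\le t$ and $|w_{T_m}|\le C_1m$, while $n'_m$ and $n''$ lie in a fixed compact set. Condition on the first and third factors, on this event. The middle factor still has law $\mu_1$, whose density is bounded below on compact sets. So the law of the image $z\in V$ of $\log(n'_m\nu un''u^{-1})$ dominates a fixed multiple of Lebesgue measure on the unit ball.

By \eqref{form}, $v_t=\rho(w_{T_m})z=A^mv$ with $v=(1+b)kz$. Here $\operatorname{dist}(v,V')\le|z|$, $|\beta(v)|=|\beta(z)|$ and $Y_mv=Y_mkz$. For $C_0$ large, at least half of the points $z$ of the unit ball give $v_t\in\Omega_m$.
\end{proof}

\subsection{The upper bound over a reductive base}

\begin{prop}\label{base}
Suppose that $\rho(H)$ is bounded and $Q=S\times\R^k$, with $S$ compact semisimple. Then $G$ has Euclidean rate.
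\end{prop}

\begin{proof}
Choose $X\in\R^k$ so that the components of $a(g_t)$ in $\R X$ and in $\ker\chi$ are independent. Then $H=S\times\R^{k-1}$, and the closure $\sK$ of $\rho(H)$ is a compact group of automorphisms of $E$ commuting with $\rho(e^{sX})$. Let $0<\ve\le1$ and $\lambda=\ve^2/2$. Define
\[
\mathcal R=\int_0^\infty\lambda e^{-\lambda s}\mu_s\,ds,\qquad
\kappa=\E\int_0^{T_1}\lambda e^{-\lambda s}\delta_{g_s}\,ds,\qquad
\nu^x_m=\E\big[e^{-\lambda T}\delta_{xg_T}\big],\quad T=T_{m-\chi(x)} .
\]
Put $\nu=\nu_1^e$ and $\omega_b=\ve^{-1}\nu^{*b}*\kappa$. Since $\|\kappa\|=1-e^{-\ve}$, we have $\|\omega_b\|\le1$. Let $x$ belong to the unit ball of $Q$. We shall prove
\begin{equation}\label{res}
\|\delta_x*\mathcal R-\mathcal R\|\le C\ve .
\end{equation}
This suffices. Indeed $\mu_t=\mathcal R*(\mu_t-\lambda^{-1}\partial_t\mu_t)$, so Proposition~\ref{time} with $\ve=t^{-1/2}$ gives $D_t(x)\le Ct^{-1/2}$, and \eqref{vertical} handles $E$.

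By the strong Markov property, up to a measure of mass $O(\ve)$,
\begin{equation}\label{WH}
\delta_x*\mathcal R=\ve\sum_{m\ge16}\nu^x_l*\omega_b,\qquad l=\lfloor m/2\rfloor,\quad b=m-l .
\end{equation}
Left translation by $h\in H$ factors as $\theta_{\rho(h)}\circ\tau_h$, where $\tau_h(nw)=nhw$ and $\theta_k(nw)=k(n)w$ for $k\in\sK$. We treat the two maps separately.

\emph{Step 1: the maps $\tau_h$.} The measure $\kappa*\mu_s$ has the same mass as $\kappa$, and dominates the part of $\kappa$ coming from times larger than $s$. Hence $\|\kappa*\mu_s-\kappa\|\le2\lambda\E\min(T_1,s)\le C\ve^2\sqrt s$. By symmetry of $\mu_s$, $\|\mu_s*\delta_h-\mu_s\|=D_s(h)$. Take $r=1+|h|$ and $s=r/\ve$. Then \eqref{holder} gives $\|\omega_b*\delta_h-\omega_b\|\le C(\ve r)^{1/3}$.

For $h\in\R^{k-1}$, $\tau_h$ is right translation by $h$. For $h\in S$, it fixes the right convolution of $\omega_b$ by the Haar measure of $S$. Therefore
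\begin{equation}\label{tau}
\|\tau_h\omega_b-\omega_b\|\le C\big(\ve(1+|h|)\big)^{1/3},\qquad h\in H .
\end{equation}

\emph{Step 2: the maps $\theta_k$.} For a Borel set $B$, the function $g\mapsto\nu_1^g(B)$ solves $Lu=\lambda u$ on $\{\chi<1\}$, and $\nu_1^n=\delta_n*\nu$ for $n\in E$. By (A), every differential operator $P$ generated by left translations by $E$ satisfies
\begin{equation}\label{smooth}
|P\nu|\le C_P\,\nu,\qquad\text{hence}\qquad|P\omega_1|\le C_P\,\omega_1 .
\end{equation}
Now $\omega_b$ is a mixture of measures $\delta_{e^{(b-1)X}}*\varpi$, where $\varpi=\delta_{hn'}*\omega_1$, $h\in H$ and $n'=n'_{b-1}$. By \eqref{smooth}, $|P\varpi|\le C(1+[n'])^C\varpi$. The maps $\theta_k$ commute with left translation by $e^{(b-1)X}$, and they are generated by polynomial vector fields on $E$. Integrating by parts and using the moment bounds of Lemma~\ref{ladder}(c), we see that the functions
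\[
k\mapsto\int f\circ\theta_k\,d\omega_b,\qquad|f|\le1,\quad b\ge1,\quad\ve\le1,
\]
are bounded in every $C^N(\sK)$. By the Peter--Weyl expansion, there are numbers $c_\pi$, indexed by the irreducible unitary representations of $\sK$, such that $\sum c_\pi<\infty$ and
\begin{equation}\label{PW}
\Big\|\int\theta_{\rho(h)}\omega_b\,\sigma(dh)\Big\|\le\sum_\pi c_\pi\|\hat\sigma(\pi)\|,\qquad\hat\sigma(\pi)=\int\pi(\rho(h))\,\sigma(dh),
\end{equation}
for every signed measure $\sigma$ on $H$.

\emph{Step 3: projection on $Q$.} By \eqref{smooth}, $\|\delta_n*\omega_1-\omega_1\|\le C[n]$. Conjugating $n$ by $g_{T_{b-1}}$ and using Lemma~\ref{ladder}(c), we get $\|\delta_n*\omega_b-\omega_b\|\le Ce^{-cb}[n]$. Under $\nu_l^x$, the factor $n$ in $g=wn$ has bounded moments, by the proof of the same lemma. So in \eqref{WH} we may replace $\nu_l^x$ by its projection $\bar\nu_l^x$ on $Q$, with total error $O(\ve)$.

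We regard $\bar\nu^x_l$, which is carried by $e^{lX}H$, as a measure on $H$, and put $\cK_l=\bar\nu_l^x-\bar\nu_l^e$. In view of \eqref{tau} and \eqref{PW}, the estimate \eqref{res} follows from
\begin{equation}\label{two}
\sum_{l\ge8}\int\big(\ve(1+|h|)\big)^{1/3}\,|\cK_l|(dh)\le C,\qquad\sup_\pi\sum_{l\ge8}\|\hat\cK_l(\pi)\|\le C .
\end{equation}

\emph{Step 4: proof of \eqref{two}.} The gradient estimate in (B), applied on $Q$, gives $|\cK_l|\le C(l^{-1}+\ve)\bar\nu_l^e$. The $\R^{k-1}$ component of $w_{T_l}$ has a Cauchy law of scale $l$, and $\E e^{-\lambda T_l}=e^{-\ve l}$. By the Cauchy--Schwarz inequality, the first sum is at most $C\sum_l(l^{-1}+\ve)(\ve l)^{1/3}e^{-\ve l/2}\le C$.

For the second sum, suppose first that $\pi$ is nontrivial on $S$. By (A), $\bar\nu_1^e\ge c\,\delta_s*\bar\nu_1^e$ for all $s\in S$. Averaging over $s$ shows that the transform of $\bar\nu_1^e$ at $\pi$ has norm at most $1-c$. Hence $\|\hat\cK_l(\pi)\|\le2(1-c)^{l-1}$.

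Otherwise $\pi\circ\rho=e^{i\eta}$ for a linear form $\eta$ on $\R^{k-1}$. Let $|\eta|^2$ be the variance of $\eta(w_1)$ and $\vartheta=(\ve^2+|\eta|^2)^{1/2}$. The transform of $\bar\nu_l^x$ equals $\exp(i\eta(x)-(l-\chi(x))\vartheta)$. Thus $|\hat\cK_l(\pi)|\le C\vartheta e^{-(l-1)\vartheta}$, and the sum is bounded uniformly in $\vartheta$.
\end{proof}

\section{Distance in total variation in the general case}\label{S5}

\subsection{From quotients to the group}

For $|h|\le1$ put $\sigma_s=(\delta_h-\delta_e)*\mu_s$. For $s$ a power of $2$, let $A_s$ be the maximum of $1$ and of the numbers $2^{i/2}\Phi(2^i)$, $1\le2^i\le s$. We have $|\sigma_{2s}|\le|\sigma_s|*\mu_s$. By Minkowski's inequality and \eqref{diff}, the norm of $|x|$ in $L^p(|\sigma_s|)$ increases by at most $C\sqrt s\,\Phi(s)^{1/p}$ when $s$ is doubled. Summing a geometric series, we get
\begin{equation}\label{moments}
\int|x|^p\,d|\sigma_s|\le C_pA_s\,s^{(p-1)/2},\qquad p>1 .
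\end{equation}

\begin{lem}\label{iterate}
Let $\pi_1,\dots,\pi_N$ be projections onto quotients of $G$ with Euclidean rate, and let $\delta\in(0,1]$. Suppose that for all even $t\ge2$, all $r\in[t^{1/4},t^{1/2}]$ and all $\sigma$ carried by $\{|x|\le r\}$,
\begin{equation}\label{excess}
\|\sigma*\mu_t\|\le\sum_i\|\pi_i\sigma\|+C(r/\sqrt t)^{1+\delta}\|\sigma\| .
\end{equation}
Then $G$ has Euclidean rate.
\end{lem}

\begin{proof}
Let $s\ge K\geq2$ be powers of $2$, $t=Ks$ and $r=K^{\delta/8}\sqrt s$. By \eqref{moments} with $p=8/\delta$, the part of $\sigma_s$ outside $\{|x|\le r\}$ has norm at most $CA_s/(K\sqrt s)$. Apply \eqref{excess} to the remaining part, and use $\|\pi_i\sigma_s\|\le C/\sqrt s$. We obtain
\[
\sqrt{2Ks}\,\Phi(2Ks)\le C\sqrt K+CK^{-\delta/4}A_s .
\]
Fix $K$ so that $CK^{-\delta/4}\le1/2$. By induction, $A_s$ is bounded.
\end{proof}

\begin{prop}\label{t one}
A one-sided group which is not sheared has Euclidean rate.
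\end{prop}

\begin{proof}
The ideal $[\fq,\operatorname{rad}\fq]$ lies in $\ker\chi$ and acts nilpotently on $\fe$, hence trivially. The corresponding subgroup $N_0$ is normal in $G$. The quotient $G/N_0$ has Euclidean rate by Proposition~\ref{base}, and so has $G/E$ by (B). We check \eqref{excess} for these two quotients. Let $t=2n$ and $\ve=r/\sqrt t$.

In the embedding $Q\subset\hat N\rtimes\sK$ of (B), we have $N_0\subset\hat N$. Let $k$ be the step of $\hat N$. Choose coordinates $v_i$ in complements for the lower central series. At large scale, the length of $e^v$ is comparable to $\max_i|v_i|^{1/i}$ \cite{Gui}. Let $h\in N_0$ and $g\in G$ satisfy $|h|\le2r$ and $|g|\le R$, with $R\geq r$. Since $E$ commutes with $N_0$, the $i$th coordinate of $g^{-1}hg$ is $O(rR^{i-1})$, and so $|g^{-1}hg|\le Cr^{1/k}R^{1-1/k}$. Take $R=\ve^{-1/(2k)}\sqrt t$. Then \eqref{holder} and \eqref{diff} give
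\[
D_n(g^{-1}hg)\le C\ve^{1/(3k)},\qquad\P(|g_n|>R)\le C\ve^2 .
\]

Write $\mu_n=\mu'+\mu''$, where $\mu''$ is the contribution of the event $\cN_n(\fe)\ge e^{-C_0r}$. By \eqref{tail}, $\|\mu''\|\le C\ve$. Hence $\mu''*\mu_n$ is moved by at most $C\ve^{1+1/(3k)}$ under left translation by $h$ as above. For $C_0$ large, \eqref{shift} and \eqref{dist} show that $\mu'$ is moved by at most $Ce^{-r}\le C\ve^2$ under elements of $E$ of length at most $2r$. Apply \eqref{lift} to $\mu'*\mu_n$ with $I=E$, and to $\mu''*\mu_n$ with $I=N_0$.
\end{proof}

\subsection{Separation of the one-sided quotients}

We return to a general simply connected amenable group with $\fe\ne0$. A \emph{ray} is a half-line $\alpha=\R_{>0}\chi$, where $\chi$ is a nonzero weight of $\fe$. Let $\fii_\alpha$ be the smallest submodule of $\fe$ such that all weights of $\fe/\fii_\alpha$ lie in $\alpha\cup\{0\}$. By minimality,
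\begin{equation}\label{top}
\fii_\alpha\text{ has no top weight in }\alpha\cup\{0\}.
\end{equation}
The algebra $\fg/\fii_\alpha$ is one-sided or of type R. To see this, take $X$ with $\chi(X)>0$. The sum of the generalized eigenspaces of $\ad X$ with positive real part is an ideal, and the sum of those with zero real part is a complementary subalgebra of type R.

For a module $V$, let $\cS_V(r,t)$ be the event that some $\xi\in V^*$, called a \emph{witness}, satisfies
\[
|\xi|\ge e^{-r},\qquad\sup_{s\le t}|\xi\rho(g_s)|\le1 .
\]
If $V$ has no zero top weight, Proposition~\ref{logdet} with $B_j=I$ gives
\begin{equation}\label{surv}
\P(\cS_V(r,t))\le C(r+\log t)/\sqrt t,\qquad r,t\ge1 .
\end{equation}
We need a better exponent in one situation. Write $|\xi|_W$ for the norm of the restriction of $\xi$ to a subspace $W$.

\begin{lem}\label{kill}
Let $V_1\subset V$ be an irreducible submodule of weight $\chi$, and suppose that $V$ has no top weight in $\R_{\ge0}\chi$. Let $\cS'(r,t)$ be the event that some witness satisfies $|\xi|_{V_1}\ge e^{-r}$. There is $\delta>0$ such that $\P(\cS'(r,t))\le C(r/\sqrt t)^{1+\delta}$ for $r\ge1$.
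\end{lem}

\begin{proof}
We may assume that $r$ is large and, after changing the norm, that $|\xi\rho(g)|_{V_1}=e^{\chi(g)}|\xi|_{V_1}$.

\emph{Step 1.} We construct a constant $K'$, a time $t_r\le Cr^2$ and an event $F_r$ of probability at least $c_1>0$, depending on the path up to $t_r$, on which
\[
\cS'(r,t_r)\text{ fails}\qquad\text{and}\qquad-K'r\le\chi(g_s)\le r/2\quad\text{for }s\le t_r .
\]
Take $N$ consecutive blocks of duration $n=\lceil16r^2\rceil$, and let $t_r=Nn$. At time $in$, choose measurably a witness $\xi$ of $\cS'(r,in)$, or any unit covector if there is none. Require that the next block satisfy the conditions of Lemma~\ref{escape}, with $4r$ in place of $r$, for the unit covector proportional to $\xi\rho(g_{in})$. Here $\theta$ is so small, in terms of $N$, that $|a(g_{in})|\le r$, $|\chi(g_{in})|\le r/2$ and $\chi(g_s)\le r/2$ throughout. This defines $F_r$.

Put $M^{[i]}=\sum_{0\le j\le in}\rho(g_j)\rho(g_j)^T\ge I$. On $F_r$, \eqref{growth} gives $\log\det M^{[N]}\le C_1r$ for large $r$, with $C_1$ independent of $N$. Suppose that $\cS'(r,t_r)$ also holds. Then at each stage $\xi M^{[i]}\xi^T\le Nn+1$. On the other hand $|\xi\rho(g_{in})|\ge e^{-3r/2}$, whence $\xi M^{[i+1]}\xi^T\ge e^{5r}$. By \eqref{det}, $\log\det M^{[N]}\ge Nr$. This is impossible if we fix $N>C_1$.

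\emph{Step 2.} If $\chi=0$, then on $\cS'(r,t)$ each of $\lfloor t/t_r\rfloor$ independent copies of $F_r$ fails, and we are done.

Otherwise, $x_s=r-\chi(g_s)$ is a Brownian motion, which stays nonnegative on $\cS'(r,t)$. Let $\tau_j$ be its hitting time of $r_j=(K'+2)^jr$. A witness transported to time $\tau_j$ is a witness, with parameter $r_j$, for the shifted path. From $r_j$, the process $x$ reaches $r_{j+1}$ before $0$ with probability $1/(K'+2)$. On the shifted event $F_{r_j}$, it first stays in $[r_j/2,(K'+1)r_j]$ for a time $t_{r_j}$, at the end of which no witness is left. So the conditional probability of reaching $r_{j+1}$ with a witness is at most $(1-c_1/2)/(K'+2)$. For some $\delta'>0$ and all $J$, it follows that
\[
\P(\cS'(r,t))\le\P(\cS'(r,\tau_J))+\P(0\le x_s\le r_J\text{ for }s\le t)\le(r/r_J)^{1+\delta'}+Ce^{-ct/r_J^2}.
\]
Choose $r_J$ of order $r(\sqrt t/r)^{1-\ve}$, with $\ve$ small.
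\end{proof}

\begin{prop}\label{sep}
There is $\delta>0$ such that, for $t\ge1$ and $r\ge t^{1/4}$,
\[
\P\Big(\bigcap_\alpha\cS_{\fii_\alpha}(r,t)\Big)\le C(r/\sqrt t)^{1+\delta}.
\]
\end{prop}

\begin{proof}
We may assume that no $\fii_\alpha$ is zero. Fix a composition series $0=V_{\alpha,0}\subset V_{\alpha,1}\subset\cdots$ of each $\fii_\alpha$, and let $m$ be the sum of their lengths. Define $K$ by $\sqrt t/r=K^{3(m+1)}$. We may assume that $K$ is large.

Let $\xi_\alpha$ be witnesses. One of the $m+1$ intervals $(R,K^3R]$, where $R=K^{3i}r$ and $0\le i\le m$, contains none of the $m$ numbers $-\log|\xi_\alpha|_{V_{\alpha,k}}$, $k\ge1$. For this $R$ there are indices $k_\alpha$ with
\[
|\xi_\alpha|_{V_{\alpha,k_\alpha}}\ge e^{-R},\qquad|\xi_\alpha|_{V_{\alpha,k_\alpha-1}}\le e^{-K^3R}.
\]
There are boundedly many choices of $R$ and $(k_\alpha)$, and we fix one. Put $t_1=R^2$ and $t_2=t_1+K^2R^2\le t/2$. For a small $\ve>0$, discard the event that $\ell_{t_1}>K^\ve R$ or $\ell_{t_2}>K^{1+\ve}R$. Its probability is $O(K^{-p})$ for every $p$. What remains implies three independent events, which concern the increments on $[0,t_1]$, $[t_1,t_2]$ and $[t_2,t]$.

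For any $\alpha$, the first piece satisfies $\cS_{\fii_\alpha}(r,t_1)$, and by \eqref{growth} the last satisfies $\cS_{\fii_\alpha}(CK^{1+\ve}R,t/2)$. By \eqref{surv}, the product of these two probabilities is at most $CK^{1+\ve}r/\sqrt t$.

For the middle piece, modify $\xi_\alpha\rho(g_{t_1})$ by a covector of norm at most $e^{-K^3R+CK^\ve R}$, so that it vanishes on $V_{\alpha,k_\alpha-1}$. By \eqref{growth}, its orbit up to time $t_2$ changes by at most $1$. Thus, for each $\alpha$, the middle piece satisfies $\cS'(CK^\ve R,K^2R^2)$ for
\[
V=\fii_\alpha/V_{\alpha,k_\alpha-1},\qquad V_1=V_{\alpha,k_\alpha}/V_{\alpha,k_\alpha-1}.
\]
We claim that these events have joint probability at most $CK^{-(1-\ve)(1+\delta_0)}$, for some $\delta_0>0$ independent of $\ve$. Let $\chi_\alpha$ be the weight of $V_1$. If $\chi_\alpha\in\alpha\cup\{0\}$ for some $\alpha$, the claim follows from \eqref{top} and Lemma~\ref{kill}.

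Otherwise, take any $\alpha$ and let $\alpha'$ be the ray of $\chi_\alpha$. Then $\chi_\alpha$ and $\chi_{\alpha'}$ are nonzero and not positively proportional, and both stay below $CK^\ve R$ for a time $K^2R^2$. This confines a Brownian motion to an interval, or to a planar wedge of angle $\varphi<\pi$. The claim follows from the exit time estimate for wedges \cite{Spi}, with any $\delta_0<\pi/\varphi-1$.

For $\ve$ small, the product of the three probabilities is at most $CK^{-\delta_0/2}r/\sqrt t$.
\end{proof}

\begin{prop}\label{reduce}
If $\fg$ has no sheared quotient, then $G$ has Euclidean rate.
\end{prop}

\begin{proof}
By (B) we may assume $\fe\ne0$. Each quotient $G/\exp\fii_\alpha$ has Euclidean rate, by (B) or Proposition~\ref{t one}. We check \eqref{excess} for these quotients. Let $n^{1/4}\le r\le n^{1/2}$, with $n$ large, and let $R=C_0r$.

Suppose that $\cN_n(\fii_\alpha)\ge e^{-R}$ for all $\alpha$. By Lemma~\ref{gauss}, with conditional probability at least $1/2$ there are covectors $\xi_\alpha$ with $\xi_\alpha M_n\xi_\alpha^T\le1$ and $|\xi_\alpha|_{\fii_\alpha}\ge ce^{-R}$. Then $|\xi_\alpha\rho(g_{j-1})|\le C$ for each $j\le n$ such that $\ve_j=1$ and $|\eta_j|\le1$. Outside an event of probability $O(1/n)$, every $s\le n$ is within $n^{1/10}$ of such an index, and $Z_j\le n^{1/10}$ for all $j\le n$. In that case
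\[
\sup_{s\le n}|\xi_\alpha\rho(g_s)|\le Ce^{Cn^{1/5}}\le e^R,
\]
so all the events $\cS_{\fii_\alpha}(3R,n)$ occur. Proposition~\ref{sep} yields
\[
\P\big(\min_\alpha\cN_n(\fii_\alpha)\ge e^{-R}\big)\le C(r/\sqrt n)^{1+\delta},
\]
where we may take $\delta\le1$.

Partition the complementary event according to the first $\alpha$ with $\cN_n(\fii_\alpha)<e^{-R}$. For $C_0$ large, \eqref{shift} and \eqref{dist} show that the corresponding part of $\mu_n$ is moved by at most $Ce^{-r}\le Cr^2/n$ under elements of $\exp\fii_\alpha$ of length at most $2r$. Now \eqref{lift} gives \eqref{excess}, and Lemma~\ref{iterate} concludes.
\end{proof}

\subsection{Proof of Theorem \ref{T}}\label{Send}

Let $G$ now be any connected Lie group. By \eqref{LP} it suffices to estimate $\Phi$. Case (i) follows from Doeblin's condition for $\mu_1$. If $\Phi(t)\to0$, the densities of $\mu_t$ satisfy Reiter's condition and $G$ is amenable. Since $\Phi$ is nonincreasing, this proves (iv).

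Let $G$ be amenable. The upper bounds in (ii) and (iii) are Propositions~\ref{reduce} and~\ref{upper}, applied to the universal cover $\tilde G$. The estimate \eqref{diff} also passes to $G$, so $\P(|g_t|\le K\sqrt t)\ge3/4$ for some $K$. If $G$ is not compact, there is $h$ with $|h|=3K\sqrt t$, and then $D_t(h)\ge1$. This is the lower bound in (ii).

In case (iii), $\tilde G$ maps onto a simply connected sheared group $E\rtimes Q$. A central element of that group commutes with $e^X$, so it belongs to $Q$. The map $nw\mapsto n$ therefore defines a function on $G$ itself. Proposition~\ref{lower} gives $D_t(h)\ge ct^{-1/2}\log t$ for large $t$, where $h\in G$ is the image of a lift of $y$ to $\tilde G$. \qed

\section{Application to gradient inequalities and harmonic functions}\label{S6}

\begin{proof}[Proof of Corollary \ref{C}]
The supremum of $\|\nabla P_tf\|_\infty$ over $\|f\|_\infty\le1$ equals $2\Lambda(t)$. The gradient statements thus follow from Theorem~\ref{T} and (A). The bound on $LP_t$ is Proposition~\ref{time}, which passes from $\tilde G$ to $G$.

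Let $Lu=0$, with $u$ of growth $o(r/\log r)$, or $o(r)$ if there is no sheared quotient. After lifting $u$, we may assume that $G$ is simply connected. As $u$ grows at most linearly, $P_su=u$. So $u(h)-u(e)=\int u\,d\sigma_s$ for $|h|\le1$. For $s$ a power of $2$, \eqref{moments} with $p=2$ and the Cauchy--Schwarz inequality give
\[
\|\sigma_s\|\le A_s/\sqrt s,\qquad\int|x|\,d|\sigma_s|\le CA_s .
\]
Here $A_s=O(\log s)$ in general, and $A_s=O(1)$ if there is no sheared quotient. The set $\{|x|\le s^{1/4}\}$ contributes $O(s^{-1/4}\log s)$ to $\int u\,d\sigma_s$. Outside this set $|u(x)|\le o(1)|x|/A_s$, so the remaining contribution also tends to $0$. Hence $u(h)=u(e)$. Applying this to the left translates of $u$ shows that $u$ is constant.
\end{proof}

\end{document}
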